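\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ol}{\overline}
\newcommand{\Td}{\widetilde}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Analytic discs and smoothness theorems for singularities]
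{Analytic discs and smoothness theorems for singularities with standard contact link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal isolated complex singularity of any dimension is smooth if its link is contactomorphic to the standard contact sphere. This is Seidel's conjecture, proved by Mumford in dimension two and by McLean in dimension three. The main step is a proof of Shokurov's conjecture on minimal log discrepancies, including the equality case, for every isolated singularity containing an analytic disc that passes through the singular point and can be pushed off it. As applications, we show that a compact Sasakian manifold of dimension $2n-1$, possibly irregular, has an $\R$-equivariant CR embedding into $\C^n$ if and only if it is contactomorphic to the standard sphere, and that every Sasaki--Einstein metric on the standard contact sphere is round.
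\end{abstract}

\maketitle \tableofcontents

\section{Introduction and statement of the main results}\label{s-intro}

Let $(X,T^{1,0}X)$ be a compact connected strongly pseudoconvex CR manifold of dimension $2n-1$, $n\geq2$. For $n\geq3$, Boutet de Monvel~\cite{BdM75} embedded $X$ into some $\C^N$. When $X$ is torsion free, that is, Sasakian, Herrmann, Hsiao and Li~\cite{HHL17} gave an analytic construction of an embedding which is equivariant for the Reeb flow, even if this flow is irregular (see also~\cite{OV07,vC11}). Neither theorem controls $N$. The embedded manifold bounds a Stein space with isolated singularities~\cite{HL75}, and these singularities are the first obstruction to reaching the least possible value $N=n$. Deciding from $X$ alone whether they are present is the regularity part of the complex Plateau problem~\cite{Ya81}. The basic case is that of the link of a normal isolated singularity $(V,0)$, the intersection of $V$ with a small sphere. Every Sasakian manifold is contactomorphic to such a link.

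Let us recall what is known. For $n=2$, Mumford~\cite{Mu61} proved that $V$ is smooth if its link is simply connected. For $n\geq3$ the topology of the link does not suffice, since Brieskorn~\cite{Br66} found singular points whose links are diffeomorphic to spheres. Seidel conjectured that the contact structure does suffice: $V$ should be smooth if its link is contactomorphic to the standard sphere (see~\cite{McL16}). McLean~\cite{McL16} proved that in this situation the minimal log discrepancy has the same value as at a smooth point,
\begin{equation}\label{e-mld}
\mld(V,0)=n.
\end{equation}
For $n=3$, \eqref{e-mld} implies smoothness by the classification of terminal threefold singularities (see~\cite{Ma96}), and so he settled the conjecture in that dimension.

No such classification is available for $n\geq4$. Shokurov~\cite{Sh02} conjectured that $\mld(V,0)\leq n$, with equality only at smooth points. This is known for special classes such as local complete intersections~\cite{EMY03,EM04}. For isolated Fano cone singularities, Li and Zhou~\cite{LZ25} proved the inequality and related the equality case to a characterization of weighted projective spaces. To our knowledge, both conjectures have remained open in general for $n\geq4$.

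In this paper we prove Seidel's conjecture in all dimensions. The idea is to use the contact structure a second time. Besides \eqref{e-mld}, it gives a disc through $0$ which is a limit of discs avoiding $0$. Among such discs we take one of minimal order. It plays the role of a minimal rational curve in the work of Mori~\cite{Mo79} and of Cho, Miyaoka and Shepherd-Barron~\cite{CMS02} (see also~\cite{Ke02}), although here there is no compact family of curves. An index computation shows that, under \eqref{e-mld}, the deformations of this disc form finite coverings of $V$. The key observation is that the velocity vectors of the discs through a point $x$ fill a set of fixed volume in $T_xV$, however close $x$ is to $0$. From this we deduce that the tangent bundle of $V\setminus\{0\}$ becomes trivial on a finite covering, and smoothness follows.

We turn to the precise statements; the notation is collected in Section~\ref{s-prelim}.

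\begin{theorem}\label{t-main}
Let $(V,0)$ be a normal isolated singularity of dimension $n\geq2$. If its link is contactomorphic to the standard contact sphere $S^{2n-1}$, then $V$ is smooth at $0$.
\end{theorem}

The proof has two independent parts, joined by the following notion. Let $\Delta$ be the unit disc.

\begin{definition}\label{d-disc}
A smoothable disc in $(V,0)$ is a non-constant holomorphic map $u:\Delta\to V$ with $u(0)=0$ which is a locally uniform limit of holomorphic maps $\Delta\to V\setminus\{0\}$.
\end{definition}

\begin{theorem}\label{t-exist}
Under the assumptions of Theorem~\ref{t-main}, $(V,0)$ contains a smoothable disc.
\end{theorem}

\begin{theorem}\label{t-mld}
Let $(V,0)$ be a $\Q$-Gorenstein normal isolated singularity of dimension $n\geq2$ which contains a smoothable disc. Then $\mld(V,0)\leq n$, and equality holds only if $V$ is smooth at $0$.
\end{theorem}

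\begin{remark}
A smoothable disc exists, for instance, if there is a finite holomorphic germ $(\C^2,0)\to(V,0)$. We do not know whether every isolated log terminal singularity contains one, so we do not obtain Shokurov's conjecture for all isolated singularities. Note also that Theorem~\ref{t-main} concerns links. We make no claim about the Stein filling of an arbitrary CR structure on the standard contact sphere.
\end{remark}

\subsection{Applications: Equivariant embeddings of Sasakian manifolds into $\C^n$}

Let $X$ be a compact connected Sasakian manifold of dimension $2n-1$, $n\geq2$, and write $x\mapsto\eta\circ x$, $\eta\in\R$, for its Reeb flow. The next theorem says when the equivariant embedding theorem of~\cite{HHL17} holds with $N=n$.

\begin{theorem}\label{t-sasaki}
The following are equivalent:
\begin{itemize}
\item[(i)] $X$ is contactomorphic to the standard sphere.
\item[(ii)] $X$ admits a CR embedding into $\C^n$.
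\item[(iii)] There are $\nu_1,\ldots,\nu_n>0$ and a CR embedding $\Phi:X\to\C^n$ with
\[\Phi(\eta\circ x)=\big(e^{i\nu_1\eta}\Phi_1(x),\ldots,e^{i\nu_n\eta}\Phi_n(x)\big),\quad x\in X,\ \eta\in\R.\]
\end{itemize}
\end{theorem}

\begin{proof}
The K\"ahler cone $X\times\R_+$, with radial coordinate $r$, becomes a normal affine variety $V\subset\C^N$ after adding the vertex $0$. The embedding can be chosen so that $r\partial_r$ and the Reeb field act on the coordinates by $e^{\nu_js}$ and $e^{i\nu_j\eta}$, with $\nu_j>0$ (see~\cite{OV07,vC11}). The functions $(1-s)r^2+s\varepsilon^{-2}|z|^2$, $0\leq s\leq1$, are strictly plurisubharmonic on $V\setminus\{0\}$ and have positive derivative along $r\partial_r$. By Gray's theorem, applied to their level sets at height $1$, $X=\{r=1\}$ is contactomorphic to the link of $(V,0)$.

Assume (i). By Theorem~\ref{t-main}, $V$ is smooth at $0$, so $n$ of the coordinates $z_j$ form a chart there. The resulting equivariant map $V\to\C^n$ is biholomorphic, because the radial flow contracts both spaces to the origin. This gives (iii), and (iii) implies (ii). Assume (ii). Then $X$ bounds a strongly pseudoconvex domain in $\C^n$. A normal Stein filling is determined by the CR functions on its boundary, so $\{r<1\}\subset V$ is smooth. Hence the link is the standard sphere.
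\end{proof}

\begin{corollary}
A Sasaki--Einstein manifold which is contactomorphic to the standard sphere is isometric to the round sphere.
\end{corollary}

\begin{proof}
We use the Lichnerowicz bound as in~\cite{GMSY07}. By the preceding proof the cone is $\C^n$, with weights $\nu_1,\ldots,\nu_n>0$. Away from the vertex it is Ricci-flat and simply connected. It therefore has a parallel holomorphic volume form, which is homogeneous of degree $n$. This form is a constant multiple of $dz_1\wedge\cdots\wedge dz_n$, so $\sum\nu_j=n$. Each $z_j|_X$ is an eigenfunction of the Laplacian with eigenvalue $\nu_j(\nu_j+2n-2)$, and Lichnerowicz's estimate gives $\nu_j\geq1$. Thus all $\nu_j$ equal $1$, and $X$ is round by Obata's theorem.
\end{proof}

\subsection{Applications: A contact characterization of quotient singularities}

\begin{corollary}
A normal isolated singularity of dimension $n\geq2$ is a quotient singularity if and only if its link has a finite covering contactomorphic to the standard sphere.
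\end{corollary}

\begin{proof}
Finite connected coverings of the link correspond to normal germs $(V_1,0)$ which are finite over $(V,0)$ and unramified outside $0$. The covering is contactomorphic to the link of $V_1$ (see Section~\ref{s-links}). If this link is standard, then $V_1$ is smooth by Theorem~\ref{t-main}, and the covering is Galois because the sphere is simply connected. The converse follows by taking $V_1=\C^n$.
\end{proof}

\section{Preliminaries}\label{s-prelim}

\subsection{Some standard notations}\label{s-notation}

Let $\T=\partial\Delta$ and let $H=H^1(\T)$ be the Sobolev space, a Banach algebra of continuous functions. Let $\cA\subset H$ be the subalgebra of functions which extend holomorphically to $\Delta$. For $k\geq0$ put
\[\Pi_k\Big(\sum_{j\in\mathbb Z}c_jt^j\Big)=\sum_{j\geq k}c_jt^j .\]
We write $\wind h$ for the winding number of a nowhere vanishing function $h$ on $\T$. We use three elementary facts.
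\begin{itemize}
\item[(F1)] Composition with a holomorphic function, which may also depend holomorphically on $t$, is a holomorphic map on the open subset of $H^N$ or $\cA^N$ where it is defined.
\item[(F2)] Let $q$ be a monic polynomial of degree $d$ with all zeros in $\Delta$. Every $h\in\cA$ is uniquely $r+qw$ with $\deg r<d$ and $w\in\cA$, and $(r,w)$ is holomorphic in $(h,q)$. If $h$ is close to $t^d$ times a unit of $\cA$, then $h$ is a unit times a monic polynomial of degree $d$, its Weierstrass polynomial, which is holomorphic in $h$.
\item[(F3)] For $g\in GL_n(H)$ and $k_1,\ldots,k_n\geq0$, the Toeplitz operator
\[\cA^n\to\bigoplus_it^{k_i}\cA,\qquad f\mapsto\big(\Pi_{k_i}(gf)_i\big)_{i},\]
is Fredholm of index $\sum k_i-\wind\det g$.
\end{itemize}

\subsection{Links and discrepancies}\label{s-links}

Let $(V,0)\subset(\C^N,0)$ be a normal germ of dimension $n\geq2$ such that $V^*=V\setminus\{0\}$ is smooth. We shrink the representative $V$ freely. Put $V_r=V\cap\{|z|\leq r\}$. For small $\varepsilon$, the function $|z|$ has no critical point on $V_\varepsilon\setminus\{0\}$, and $X=\partial V_\varepsilon$ is the link. It is connected, and its complex tangencies are the kernel of the contact form induced by
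\[\lambda=\tfrac12\sum_j(x_j\,dy_j-y_j\,dx_j).\]
One gets the same contact manifold on replacing $|z|$ by $|\varphi|$, for any finite holomorphic germ $\varphi:(V,0)\to(\C^{N'},0)$ which is an immersion on $V^*$ (see~\cite{CNP06}). Every such germ $(V,0)$ is algebraic~\cite{Ar69}.

The germ is $\Q$-Gorenstein if for some $\ell\geq1$ there is a nowhere vanishing holomorphic section $\omega$ of $K_{V^*}^{\otimes\ell}$. For $v_1,\ldots,v_n\in T_xV^*$ we write
\[\omega(v_1,\ldots,v_n)=\big\langle\omega,(v_1\wedge\cdots\wedge v_n)^{\otimes\ell}\big\rangle.\]
If $E$ is a divisor over $0$ on a resolution and $\omega$ has order $\ell a(E)$ along $E$, then $a(E)$ is the discrepancy of $E$. The minimal log discrepancy $\mld(V,0)$ is the infimum of $a(E)+1$ over all such $E$. It equals $n$ at a smooth point. The germ is log terminal if $\mld(V,0)>0$.

\begin{theorem}[McLean~\cite{McL16}]\label{t-mclean}
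If the link of $(V,0)$ is contactomorphic to the standard sphere, then $(V,0)$ is $\Q$-Gorenstein and $\mld(V,0)=n$.
\end{theorem}

Theorem~1.1 of~\cite{McL16} and its corollary state that the minimal discrepancy is $n-1$. There discrepancies are defined numerically, which is possible because $H^2(X,\Q)=0$. A numerically $\Q$-Gorenstein singularity with positive discrepancies is $\Q$-Gorenstein by \cite[Section~5]{BdFFU15}.

\begin{theorem}[{\cite[Theorem 6.1]{GKKP11}}]\label{t-lz}
A log terminal singularity whose tangent sheaf is free is smooth.
\end{theorem}

\section{Smoothable discs in singularities with standard link}\label{s-spheres}

In this section we prove Theorem~\ref{t-exist}. We use the family of holomorphic spheres introduced by Gromov~\cite{Gr85} and by Eliashberg, Floer and McDuff~\cite{McD91} to study fillings of the standard sphere. We only consider spheres which avoid $0$, so the standard theory in~\cite{MS12} applies.

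\subsection{A family of holomorphic spheres}

After composing with complex conjugation if necessary, the contactomorphism $X\to S^{2n-1}$ preserves coorientations. It then identifies $(X,\lambda)$ with the boundary of a compact star-shaped domain $K\subset\C^n$, carrying the standard Liouville form. The Liouville flows extend this identification to collars.

Choose $R$ with $K$ inside the open ball $B_R\subset\C^n$. Compactify the open disc of radius $2R$ to a symplectic sphere $S^2$ by adding a point $\infty$. Then $B_R\subset S^2\times\C^{n-1}$, and we put
\[Z=(V_\varepsilon\setminus\{0\})\cup_X\big((S^2\times\C^{n-1})\setminus\operatorname{int}K\big),\qquad Z_\infty=\{\infty\}\times\C^{n-1}.\]
This is a connected manifold with a symplectic form $\Omega$. On $Z\setminus Z_\infty$ the Liouville forms glue to a primitive of $\Omega$, again denoted by $\lambda$. Since $Z$ is diffeomorphic to $S^2\times\C^{n-1}$ minus a point, $H_2(Z,\mathbb Z)$ is generated by the class $\beta$ of $S^2\times\{w\}$, $|w|>R$. We have $c_1(\beta)=2$ and $\beta\cdot Z_\infty=1$.

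Consider $\Omega$-tame almost complex structures $J$ which equal the complex structure of $V$ on $V_{\varepsilon/2}\setminus\{0\}$ and a fixed product structure outside $B_R$. Let $U\subset Z$ be the open region in between. Every $J$-sphere in the class $\beta$ is simple, and it meets $Z_\infty$ in exactly one point. If it avoids $U$, it is a sphere $S^2\times\{w\}$, and it is regular. If it reaches the region $|w|>R$, it is also of this form, by the maximum principle. For $J$ generic in $U$, the spheres meeting $U$ are regular as well \cite[Chapter~3]{MS12}. Fix such a $J$. The space $\cM$ of $J$-spheres in the class $\beta$ with one marked point, modulo reparametrization, is then a manifold of real dimension $2n$.

\begin{lemma}\label{l-reach}
For every $r>0$ some $J$-sphere in the class $\beta$ meets $V_r$.
\end{lemma}

\begin{proof}
Suppose that none meets $V_r$. Then the spheres through a given compact subset of $Z$ all lie in a compact subset of $Z$. Since $\beta$ generates $H_2(Z,\mathbb Z)$, they cannot bubble. By Gromov's compactness theorem, the evaluation map $\cM\to Z$ is proper. It is a diffeomorphism over the region $|w|>R$, so its degree modulo $2$ is one and it is surjective. This contradicts the assumption.
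\end{proof}

\subsection{Proof of Theorem~\ref{t-exist}}

By Lemma~\ref{l-reach} there are $J$-spheres $v_k:S^2\to Z$ in the class $\beta$ and points $p_k$ with $v_k(p_k)\to0$. Put $r=\varepsilon/8$ and choose a regular value $r_k\in(3r,4r)$ of $|v_k|$. Let $P_k$ be the component containing $p_k$ of the open set where $v_k\in V$ and $|v_k|<r_k$.

We claim that $P_k$ is a disc. Near $\ol P_k$ the map $v_k$ is holomorphic with values in $\C^N$. Along $\partial P_k$, with its boundary orientation, $v_k^*\lambda$ is therefore a positive multiple of the outward normal derivative of $|v_k|^2$, which is positive. If a component $\Sigma$ of $S^2\setminus P_k$ did not meet $v_k^{-1}(Z_\infty)$, Stokes' theorem would give
\[0<\int_\Sigma v_k^*\Omega=\int_{\partial\Sigma}v_k^*\lambda<0.\]
As $v_k^{-1}(Z_\infty)$ is a single point, $S^2\setminus P_k$ is connected. This proves the claim.

Composing $v_k$ with a Riemann map of $P_k$, we obtain holomorphic maps $u_k:\Delta\to V^*$, continuous on $\ol\Delta$, with
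\[u_k(0)\to0,\qquad |u_k|=r_k\ \text{ on }\T,\qquad \int_\Delta|u_k'|^2\leq\Omega(\beta).\]
A subsequence converges locally uniformly to a map $u:\Delta\to V$ with $u(0)=0$. Suppose that $u$ is constant, and fix $0<s<1$. For large $k$ we have $|u_k|\leq r$ on $|t|=s$. For every angle $\vartheta$ it follows that
\[4r^2\leq\Big(\int_s^1|u_k'(\rho e^{i\vartheta})|\,d\rho\Big)^2\leq\log\frac1s\int_s^1|u_k'(\rho e^{i\vartheta})|^2\rho\,d\rho .\]
Integration in $\vartheta$ gives $8\pi r^2\leq\Omega(\beta)\log(1/s)$, which is false for $s$ close to $1$. Hence $u$ is a smoothable disc. \qed

\section{The space of analytic discs}\label{s-discs}

In the rest of the paper, $(V,0)$ is a $\Q$-Gorenstein normal isolated singularity which is \emph{not} smooth, $\omega$ is as in Section~\ref{s-links}, and $u_0$ is a smoothable disc. By \emph{shrinking} $u_0$ we mean replacing it by $t\mapsto u_0(\epsilon t)$ with $\epsilon>0$ small. After shrinking, $u_0$ is holomorphic near $\ol\Delta$, it takes the value $0$ only at $t=0$, and it is a limit in $\cA^N$ of discs $\ol\Delta\to V^*$. Let $\cD$ be the germ at $u_0$ of the set of all $u\in\cA^N$ with values in $V$.

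The following lemma is an analytic form of the theorem of Grinberg--Kazhdan~\cite{GK00} and Drinfeld~\cite{Dr02} on formal arcs. We follow Drinfeld's argument.

\begin{lemma}\label{l-product}
If $u_0$ is shrunk sufficiently, there are a germ $(Y,o)$ of a finite dimensional analytic set, an analytic subset $Y_0\subset Y$, and a homeomorphism of germs
\[\chi:(Y\times\cA^n,(o,0))\to(\cD,u_0)\]
with the following properties. Both $\chi$ and $\chi^{-1}$ are restrictions of holomorphic maps between open subsets of Banach spaces. The disc $\chi(p,w)$ passes through $0$ if and only if $p\in Y_0$.
\end{lemma}

\begin{proof}
Since $u_0$ is not contained in the singular set, we can choose linear coordinates $(x,y)\in\C^n\times\C^{N-n}$ and functions $f=(f_1,\ldots,f_{N-n})$ vanishing on $V$ such that $D=\det(\partial f/\partial y)$ does not vanish identically along $u_0$. We have $D(0)=0$, because $V$ is singular. After shrinking, $D\circ u_0$ is $t^d$ times a unit, with $d\geq1$. Near $u_0(\T)$ the set $\{f=0\}$ coincides with $V$, and a disc with boundary in $V$ lies in $V$. Thus $\cD$ is defined by the equation $f\circ u=0$.

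For $u$ near $u_0$ let $q$ be the Weierstrass polynomial of $D\circ u$. By (F2) we can write uniquely
\begin{equation}\label{e-split}
u=u_0+(r+q^3w,\ s+q^2v),\qquad \deg r<3d,\quad\deg s<2d,
\end{equation}
where $r,s$ are vectors of polynomials, $w\in\cA^n$ and $v\in\cA^{N-n}$. The data $(q,r,s,w,v)$ are holomorphic in $u$. Put $u_*=u_0+(r,s)$. Conversely, data close to $(t^d,0,0,0,0)$ arise in this way from the disc \eqref{e-split} exactly when $q$ divides $D\circ u$, that is, when $q$ divides $D\circ u_*$.

Assume this, and put $u_1=u_*+(q^3w,0)$. Let $B=\partial f/\partial y$ and let $\widehat B$ be its adjugate matrix. Then $D\circ u_1=qe$ with a unit $e\in\cA$. By Taylor's formula,
\[f\circ u=f\circ u_1+q^2(B\circ u_1)v+q^4Q(v),\]
where $Q$ is holomorphic in all the data and $Q(v)=O(\|v\|^2)$. The matrix $\widehat B\circ u_1$ is invertible on $\T$. Hence $f\circ u=0$ is equivalent to
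\begin{equation}\label{e-newton}
(\widehat Bf)\circ u_1+q^3\big(ev+q(\widehat B\circ u_1)Q(v)\big)=0 .
\end{equation}
This forces $q^3$ to divide $(\widehat Bf)\circ u_1$. If it does, \eqref{e-newton} has a unique small solution $v$ by the implicit function theorem. Since $u_1\equiv u_*$ modulo $q^3$, the divisibility condition does not involve $w$. We therefore put
\[Y=\big\{(q,r,s);\ q\text{ divides }D\circ u_*,\ \ q^3\text{ divides }(\widehat Bf)\circ u_*\big\},\]
and define $\chi$ by \eqref{e-split}. If we discard the remainders in the two divisions, the same construction extends $\chi$ holomorphically to all $(q,r,s,w)$ near the base point.

Finally, $u(t)=0$ implies $D(u(t))=0$, hence $q(t)=0$, and at the zeros of $q$ we have $u=u_*$. So $u$ passes through $0$ if and only if $q$ and $u_*$ have a common zero. This defines an analytic subset $Y_0$ of $Y$.
\end{proof}

Since $u_0$ is smoothable, some irreducible component $Y'$ of $(Y,o)$ is not contained in $Y_0$. We fix one and put
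\[\cD'=\chi(Y'\times\cA^n).\]
The set $Y'\setminus Y_0$ is dense in $Y'$. Therefore \emph{every disc in $\cD'$ is a limit of discs in $V^*$}.

\begin{lemma}\label{l-dim}
Let $\zeta=(\zeta_1,\ldots,\zeta_n)$ be holomorphic coordinates on an open subset of $V^*$ containing $u_0(\T)$, and write $\omega=h\,(d\zeta_1\wedge\cdots\wedge d\zeta_n)^{\otimes\ell}$ there. Let $k_1,\ldots,k_n\geq0$. Then
\[\cY=\big\{u\in\cD';\ \Pi_{k_i}(\zeta_i\circ u-\zeta_i\circ u_0)=0\ \text{ on }\T,\ i=1,\ldots,n\big\}\]
is a germ of a finite dimensional analytic set, mapped holomorphically into $\cA^N$. Each of its irreducible components has dimension at least
\begin{equation}\label{e-index}
\sum_ik_i+\frac1\ell\wind(h\circ u_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi:Y'\times\cA^n\to\bigoplus t^{k_i}\cA$ be the map whose zero set is $\cY$. Along $u_0(\T)$ the functions $x$ of Lemma~\ref{l-product} are local coordinates on $V$. So on $\T$ we have $\zeta(u(t))=G(t,x(u(t)))$, where $G$ is holomorphic and $\partial G/\partial x$ is invertible. By \eqref{e-split} and (F1), $\Phi$ extends holomorphically to all $(q,r,s,w)$ near the base point. At the base point, $\partial_w\Phi$ is the Toeplitz operator with symbol $t^{3d}\,\partial G/\partial x$. It is Fredholm by (F3).

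Split off its kernel and cokernel and apply the implicit function theorem. This identifies $\cY$ with the zero set of $\dim\operatorname{coker}\partial_w\Phi$ holomorphic functions on $Y'\times\ker\partial_w\Phi$. Hence all components of $\cY$ have dimension at least
\[\iota=\dim Y'+\ind\partial_w\Phi .\]

To compute $\iota$, take $p\in Y'\setminus Y_0$ close to $o$ and smooth on $Y$, and let $u=\chi(p,0)$. Then $\iota$ is the index of $d\Phi$ on $T_pY\times\cA^n$. The disc $u$ takes its values in $V^*$. It extends holomorphically across $\T$, because $x\circ u$ does. Let $e_1,\ldots,e_n$ be a holomorphic frame of $u^*TV^*$ near $\ol\Delta$.

We claim that $d\chi$ is an isomorphism from $T_pY\times\cA^n$ onto $\bigoplus_j\cA e_j$. It is injective, since $\chi$ has a holomorphic left inverse, and its image lies in $\bigoplus_j\cA e_j$. For surjectivity, let $\eta_1,\ldots,\eta_m$ be holomorphic vector fields on $V$ which span the tangent space at each point of $V^*$. Every $\sigma\in\bigoplus_j\cA e_j$ can be written as $\sum c_j\,\eta_j\circ u$ with $c_j\in\cA$. It is then the derivative at $\tau=0$ of the holomorphic curve
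\[\tau\mapsto\Big(t\mapsto\exp\big(\tau\textstyle\sum_jc_j(t)\eta_j\big)(u(t))\Big)\]
of discs in $V$. This proves the claim.

Thus $d\Phi$ is the operator in (F3) with $g=(d\zeta_i(e_j))$. On $\T$ we have
\[(h\circ u)(\det g)^\ell=\omega(e_1,\ldots,e_n),\]
and the right hand side is holomorphic without zeros on $\ol\Delta$. So $-\ell\wind\det g=\wind(h\circ u)=\wind(h\circ u_0)$, and $\iota$ equals \eqref{e-index}.
\end{proof}

\section{Minimal discs and smoothness theorems}\label{s-smooth}

We now prove Theorem~\ref{t-mld} and Theorem~\ref{t-main}. We keep the assumptions of Section~\ref{s-discs}.

\subsection{Minimal discs}

By Hironaka's theorem there is a resolution $\mu:\Td V\to V$ which is the blow-up of an ideal $I=(g_1,\ldots,g_l)$ with zero set $\{0\}$, and for which $\mu^{-1}(0)$ is a divisor with simple normal crossings. We identify $\Td V\setminus\mu^{-1}(0)$ with $V^*$. A non-constant disc $u$ in $V$ has a unique lift
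\[\Td u=(u,[g_1\circ u:\cdots:g_l\circ u])\]
to $\Td V\subset V\times\mathbb P^{l-1}$. The \emph{order} of a smoothable disc $u$ is the least vanishing order of the functions $g_j\circ u$ at $t=0$. It is a positive integer, and shrinking does not change it. From now on $u_0$ is a smoothable disc of \emph{minimal order} $\nu$.

Take a chart $z=(z_1,\ldots,z_n)$ centered at $\Td u_0(0)$ in which $\mu^{-1}(0)=\{z_1\cdots z_b=0\}$, $b\geq1$. Shrink $u_0$ so that $\Td u_0(\ol\Delta)$ lies in this chart. For $i\leq b$, let $a_i$ be the discrepancy of $\{z_i=0\}$ and let $m_i\geq1$ be the vanishing order of $z_i\circ\Td u_0$ at $0$. For $i>b$ put $m_i=0$. We may also assume that $g_1\circ u_0$ is $t^\nu$ times a unit on $\ol\Delta$.

\begin{lemma}\label{l-lift}
Let $u\in\cD'$ be close to $u_0$, and suppose that $u(t_1)=0$. Then $t_1$ is the only point of $u^{-1}(0)$, and $\Td u$ is uniformly close to $\Td u_0$. In particular $z\circ\Td u\in\cA^n$, and for $i\leq b$ the function $z_i\circ\Td u$ vanishes at $t_1$ to order $m_i$.
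\end{lemma}

\begin{proof}
For small $\epsilon$, the disc $t\mapsto u(t_1+\epsilon t)$ is smoothable. By minimality, all $g_j\circ u$ vanish at $t_1$ to order at least $\nu$. By Rouch\'e's theorem, $g_1\circ u$ has exactly $\nu$ zeros. So $t_1$ is its only zero, and $u^{-1}(0)=\{t_1\}$. Moreover, the quotients $(g_j\circ u)/(g_1\circ u)$ are holomorphic on $\Delta$. On $\T$ they are close to the corresponding quotients for $u_0$, hence they are close on $\ol\Delta$. Thus $\Td u$ is close to $\Td u_0$. For $i\leq b$, the function $z_i\circ\Td u$ has $m_i$ zeros by Rouch\'e's theorem, and they all lie in $u^{-1}(0)$.
\end{proof}

The next count is a counterpart, for discs, of the description of log discrepancies by codimensions of sets of arcs~\cite{EMY03}.

\begin{lemma}\label{l-bound}
We have $\sum_{i\leq b}m_i(a_i+1)\leq n$. In particular $\mld(V,0)\leq n$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l-dim} with $\zeta=z$ and $k_i=m_i$. Here $h$ is $\prod_{i\leq b}z_i^{\ell a_i}$ times a function without zeros on the chart. Hence $\dim\cY\geq\sum_{i\leq b}m_i(a_i+1)$. Let $u\in\cY$ satisfy $u(0)=0$. By Lemma~\ref{l-lift}, $z_i\circ\Td u\in t^{m_i}\cA$ for all $i$, and the same holds for $u_0$. The equations of $\cY$ then give $u=u_0$. So the holomorphic map $\cY\to V$, $u\mapsto u(0)$, is finite at $u_0$, and $\dim\cY\leq n$.
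\end{proof}

\subsection{The equality case}

Assume from now on that $\mld(V,0)=n$. Then all $a_i+1\geq n$, and Lemma~\ref{l-bound} gives
\[b=1,\qquad m_1=1,\qquad a_1=n-1.\]
Thus $\Td u_0$ is transverse to $\mu^{-1}(0)$, and we can choose the chart so that $\Td u_0(t)=(t,0,\ldots,0)$ for small $t$. In this chart $\omega=(z_1^{n-1}h_0\,dz_1\wedge\cdots\wedge dz_n)^{\otimes\ell}$ with $h_0(0)\neq0$. Replacing $z_2$ by $\int_0^{z_2}h_0\,dz_2$, we may assume that $h_0=1$. Put
\[\zeta=(z_1,z_1z_2,\ldots,z_1z_n).\]
These are coordinates on the part of the chart where $z_1\neq0$. After shrinking $u_0$ again,
\begin{equation}\label{e-flat}
\omega=(d\zeta_1\wedge\cdots\wedge d\zeta_n)^{\otimes\ell},\qquad\zeta\circ u_0=\xi_0t,\qquad\xi_0=(\epsilon,0,\ldots,0).
\end{equation}

Let $\cD'$ be formed for this disc, and let $\cY$ be the set in Lemma~\ref{l-dim} with all $k_i=2$. It consists of the discs $u\in\cD'$ whose Fourier series on $\T$ has the form
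\begin{equation}\label{e-outer}
\zeta\circ u=\xi(u)\,t+\sum_{j\leq0}c_jt^j,\qquad\xi(u)\in\C^n.
\end{equation}
All components of $\cY$ have dimension at least $2n$. If $u\in\cY$ and $u(t_1)=0$, then by Lemma~\ref{l-lift} the map $\zeta\circ\Td u$ is holomorphic on $\Delta$ and vanishes at $t_1$. Hence
\begin{equation}\label{e-line}
\zeta\circ\Td u=\xi(u)(t-t_1).
\end{equation}
It follows that $u_0$ is the only point in the fiber over $(\xi_0,0)$ of the holomorphic map
\[\Psi:\cY\to\C^n\times V,\qquad\Psi(u)=(\xi(u),u(0)).\]
Therefore $\cY$ has pure dimension $2n$. For suitable representatives, $\Psi$ is a finite branched covering of $P\times V$, where $P$ is a ball centered at $\xi_0$. Let $\delta$ be its degree, and let $\cB\subset P\times V$ be a nowhere dense analytic set containing $P\times\{0\}$ outside which it is unramified.

Call $x\in V^*$ \emph{general} if $P\times\{x\}\not\subset\cB$. General points are dense. For such $x$, let $\cY_x$ be the closure of $\Psi^{-1}((P\times\{x\})\setminus\cB)$. Then $\xi:\cY_x\to P$ is a branched covering of degree $\delta$. We consider the velocity map
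\[\theta:\cY_x\to T_xV,\qquad\theta(u)=u'(0).\]

\begin{lemma}\label{l-liouville}
On the unramified part of $\cY_x$, with $\xi$ as local coordinates, we have
\[\omega\Big(\frac{\partial\theta}{\partial\xi_1},\ldots,\frac{\partial\theta}{\partial\xi_n}\Big)=1 .\]
\end{lemma}

\begin{proof}
If $u\in\cY_x$ passes through $0$, then \eqref{e-line} at $t=0$ shows that $\xi(u)$ lies on the line spanned by $\zeta(x)\neq0$. Since $n\geq2$, such discs are nowhere dense. By continuity it is enough to treat a disc $u$ with values in $V^*$.

Let $\xi\mapsto u_\xi$ be the local inverse of $\xi$ through $u$, and put $\sigma_k=\partial u_\xi/\partial\xi_k$. These are holomorphic sections of $u^*TV^*$. Since $u_\xi(0)=x$ is fixed,
\[\sigma_k(0)=0,\qquad\sigma_k'(0)=\partial\theta/\partial\xi_k.\]
The function $G=\omega(\sigma_1,\ldots,\sigma_n)$ is holomorphic on $\Delta$ and continuous on $\ol\Delta$. Its Taylor series starts with
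\[\omega(\sigma_1'(0),\ldots,\sigma_n'(0))\,t^{n\ell}.\]
On the other hand, by \eqref{e-outer}, on $\T$ the vector $d\zeta(\sigma_k)$ is $t$ times the $k$-th unit vector plus terms of degree at most $0$. By \eqref{e-flat}, the Fourier series of $G$ is $t^{n\ell}$ plus terms of lower degree. Hence $G=t^{n\ell}$.
\end{proof}

Fix concentric balls $P''\Subset P'\Subset P$.

\begin{lemma}\label{l-volume}
There is $c>0$ with the following property. For every general $x$ there are $u_1,\ldots,u_n\in\cY_x$ such that $\xi(u_j)\in\ol{P'}$ and
\[|\omega(\theta(u_1),\ldots,\theta(u_n))|\geq c.\]
\end{lemma}

\begin{proof}
Choose $u_1,\ldots,u_n$ in the compact set $\cY_x\cap\xi^{-1}(\ol{P'})$ so that
\[M=|\omega(\theta(u_1),\ldots,\theta(u_n))|^{1/\ell}\]
is maximal. By Lemma~\ref{l-liouville} the image of $\theta$ has interior points, so $M>0$. Let $\theta^1,\ldots,\theta^n$ be the components of $\theta$ in the basis $\theta(u_1),\ldots,\theta(u_n)$. By Cramer's rule and maximality, $|\theta^j|\leq1$ over $\ol{P'}$. By Lemma~\ref{l-liouville},
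\[|\det(\partial\theta^j/\partial\xi_k)|=M^{-1}.\]
We apply the Chern--Levine--Nirenberg inequality on $\cY_x$, integrating by parts $n$ times against cut-off functions of $\xi$. It gives
\[\int_{\xi^{-1}(P'')}dd^c|\theta^1|^2\wedge\cdots\wedge dd^c|\theta^n|^2\leq C\int_{\xi^{-1}(P')}(dd^c|\xi|^2)^n,\]
where $C$ depends only on $P'$ and $P''$. Up to factors depending only on $n$, the left integral is $\delta\vol(P'')M^{-2}$ and the right integral is $\delta\vol(P')$. So $M$ is bounded below independently of $x$.
\end{proof}

\begin{lemma}\label{l-cover}
There are a normal germ $(W,w)$ and a finite surjective map $\pi:(W,w)\to(V,0)$ such that $\pi^*TV^*$ is trivial on $W\setminus\{w\}$.
\end{lemma}

\begin{proof}
Consider the tuples $(u_1,\ldots,u_n)\in\cY^n$ with $u_1(0)=\cdots=u_n(0)$ and $\Psi(u_j)\notin\cB$ for all $j$. Their closure is a union of irreducible components of the fiber product of $n$ copies of $\cY$ over $V$. Let $\cW$ be its normalization. It has pure dimension $n^2+n$ and is finite and proper over $P^n\times V$. The function
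\[F=\omega(u_1'(0),\ldots,u_n'(0))\]
is holomorphic on $\cW$ outside the preimage of $P^n\times\{0\}$. This preimage has codimension $n\geq2$, so $F$ extends holomorphically to $\cW$.

Apply Lemma~\ref{l-volume} to a sequence of general points tending to $0$. The resulting tuples lift to $\cW$, and by properness a subsequence converges. The limit is a point $w_0\in\cW$ over some $(\boldsymbol\xi,0)\in P^n\times V$, and $|F(w_0)|\geq c$.

Take an irreducible component at $w_0$ of the preimage of $\{\boldsymbol\xi\}\times V$. Its dimension is at least $n$, since this preimage is defined by $n^2$ equations. It is finite over $V$, so it has dimension $n$ and maps onto $V$. Let $(W,w)$ be its normalization. The velocities $u_1'(0),\ldots,u_n'(0)$ are holomorphic sections of $\pi^*TV^*$ on $W\setminus\{w\}$. They form a frame near $w$, because $F(w_0)\neq0$.
\end{proof}

\subsection{Proofs of Theorem~\ref{t-mld} and Theorem~\ref{t-main}}

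The last lemma is a local version of a familiar fact about vector bundles trivialized by finite maps (compare~\cite{LS77}).

\begin{lemma}\label{l-descend}
There is a normal germ $(V_1,0)$ with a finite Galois map $(V_1,0)\to(V,0)$, unramified outside $0$, such that the tangent bundle of $V_1\setminus\{0\}$ is trivial.
\end{lemma}

\begin{proof}
Replace $W$ in Lemma~\ref{l-cover} by its Galois closure, so that $V=W/G$ for a finite group $G$ fixing $w$. Let $S$ be the module of germs at $w$ of holomorphic sections of $\pi^*TV^*$ over $W\setminus\{w\}$. Since $W$ is normal and $n\geq2$, $S$ is a free $\mathcal O_{W,w}$-module of rank $n$. The group $G$ acts on $S$. By averaging, the projection $S\to S/\mathfrak m_wS$ has a $G$-equivariant $\C$-linear section. Its image $S_0$ is a $G$-stable vector space spanned by a basis of $S$. So for every $y\neq w$ near $w$, evaluation $S_0\to T_{\pi(y)}V$ is an isomorphism.

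Let $G_0$ be the kernel of the action of $G$ on $S_0$, and put $V_1=W/G_0$. An element of $G$ which fixes $y\neq w$ acts trivially on the fiber $T_{\pi(y)}V$ of $\pi^*TV^*$ at $y$. It therefore acts trivially on $S_0$ and lies in $G_0$. Consequently $G/G_0$ acts freely on $V_1\setminus\{0\}$, and $V_1\setminus\{0\}\to V^*$ is unramified. A basis of $S_0$ is $G_0$-invariant, so it descends to a frame of the tangent bundle of $V_1\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-mld}]
At a smooth point $\mld(V,0)=n$, so assume that $V$ is singular at $0$. By Lemma~\ref{l-bound}, $\mld(V,0)\leq n$. Suppose that equality holds, and let $V_1$ be as in Lemma~\ref{l-descend}. It is log terminal, being a covering of a log terminal singularity which is unramified in codimension one \cite[Corollary~2.43]{Ko13}. Its tangent sheaf is reflexive and is trivial outside $0$, hence free. By Theorem~\ref{t-lz}, $V_1$ is smooth.

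By Cartan's linearization theorem, $(V,0)\cong(\C^n/\Gamma,0)$ for a finite group $\Gamma\subset GL_n(\C)$ acting freely outside $0$. As $V$ is singular, there is an element $\gamma\neq1$ in $\Gamma$. Write its eigenvalues as $e^{2\pi ir_j}$ with $0<r_j<1$. The weighted blow-up with weights $(r_1,\ldots,r_n)$ gives a divisor over $0$ with log discrepancy at most $\sum r_j$ (the age formula, see \cite[Section~3.2]{Ko13}). Since $\sum r_j<n$, this contradicts $\mld(V,0)=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
By Theorem~\ref{t-mclean}, $(V,0)$ is $\Q$-Gorenstein and $\mld(V,0)=n$. By Theorem~\ref{t-exist} it contains a smoothable disc. Theorem~\ref{t-mld} now shows that $V$ is smooth at $0$.
\end{proof}

\end{document}
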